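\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\PD}{\mathrm{PD}}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}

\begin{document}

\title{The compact core theorem for K\"ahler coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a covering of a compact K\"ahler manifold of dimension $n$, with more than one filtered end. We prove that if $Y$ is of finite type up to degree $n$, then it has a compact homological core. This is applied to the subgroups of fundamental groups of aspherical K\"ahler manifolds. For surfaces, every finitely presented subgroup either has a finite classifying space or has homological dimension at most $2$, and every orientable Poincar\'e duality subgroup of dimension $3$ is the fundamental group of a surface bundle over the circle.
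\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

A covering of a closed $3$--manifold with finitely generated fundamental group has a compact core \cite{Sc}. This fails in dimension four, already for a product of two hyperbolic Riemann surfaces. For such a product, however, it is enough to ask for finite presentation: by the work of Baumslag and Roseblade \cite{BR} and of Bridson, Howie, Miller and Short \cite{BHMS}, the finitely presented subgroups of its fundamental group are virtually products of at most two free or surface groups. With three factors there is a finitely presented subgroup whose third homology is not finitely generated \cite{St63}.

It is natural to ask how much of this finiteness holds for an arbitrary aspherical K\"ahler surface, where there is no product structure to exploit, and in particular what its $3$--dimensional subgroups can be. We approach the question in all dimensions, through the ends of the corresponding covering.

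Throughout, $X$ is a compact connected K\"ahler manifold of complex dimension $n\geq 2$, with universal cover $\wt X$ and fundamental group $G$. Given a subgroup $H<G$ we set $Y=\wt X/H$. For $A\subset Y$ we write $\wt A$ for its full preimage in $\wt X$.

\begin{definition}
Let $K\subset Y$ be compact. A component of $\wt X\setminus\wt K$ is \emph{deep} if its image in $Y$ is not relatively compact. The number $\tilde e(Y)$ of \emph{filtered ends} is the supremum, over all $K$, of the number of deep components.
\end{definition}

\begin{definition}
The covering $Y$ is \emph{of type $\FP_n$} if the chain complex of $\wt X$ is homotopy equivalent, over $\Z H$, to a non--negative complex of projective modules that are finitely generated in degrees $\leq n$.
\end{definition}

The number $\tilde e(Y)$ is at least the number of ends of $Y$, and does not change under finite coverings. A covering with finite $n$--skeleton is of type $\FP_n$, and type $\FP_n$ forces $H$ to be finitely generated. When $X$ is aspherical we recover the usual condition $\FP_n$ on $H$. We refer to \cite{Br} for this, for the conditions $\FP$ and $\FL$ (existence of a finite projective, respectively free, resolution of $\Z$), for the homological dimension $\hd$, and for Poincar\'e duality groups of dimension $d$, or $\PD_d$ groups.

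Extending a result of Delzant and Gromov \cite{DG}, Napier and Ramachandran proved:

\begin{proposition}\cite[Theorem 0.1]{NR08}\label{prop:NR}
If $\tilde e(Y)\geq 3$, there is a proper holomorphic map with connected fibres from $Y$ onto a Riemann surface.
\end{proposition}

Two filtered ends are not enough for this conclusion, as the infinite cyclic coverings of a simple abelian surface show. They are enough for our main result:

\begin{theorem}\label{thm:main}
Suppose that $Y$ is of type $\FP_n$ and that $\tilde e(Y)\geq 2$. Then there is a compact domain $U\subset Y$ such that
\[ H_k(\wt X,\wt U;\Z)=0\quad\text{for all }k. \]
Its boundary is smooth and Levi--flat, and each boundary component fibres over the circle.
\end{theorem}

The degree $n$ is optimal: there are infinite cyclic coverings of compact ball quotients that are of type $\FP_{n-1}$ and not of type $\FP_n$ \cite{LP}. For infinite cyclic coverings, finiteness up to the middle degree propagates to all degrees by Poincar\'e duality alone \cite{HK}. The finiteness properties of normal subgroups arising from fibrations and holomorphic $1$--forms have been studied in \cite{Ka,De,LP}, among other places. In Theorem \ref{thm:main} the subgroup is arbitrary, so there may be no deck transformations at all.

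If $X$ is aspherical and $H$ has infinite index, then $\hd H\leq 2n-1$. The next theorem describes the case of equality.

\begin{theorem}\label{thm:groups}
Let $X$ be aspherical, and let $H<G$ be of type $\FP_n$ with $\hd H=2n-1$. Then $H$ is of type $\FL$, and at least one of the following holds:
\begin{enumerate}
\item[(i)] a finite index subgroup of $H$ has the form $N\rtimes F$, where $F$ is a non--trivial free group of finite rank, and $N$ is a $\PD_{2n-2}$ group whose normalizer has finite index in $G$;
\item[(ii)] a subgroup of index at most $2$ in $H$ has the form $N\rtimes\Z$, with $N$ finitely generated.
\end{enumerate}
If $H$ is an orientable $\PD_{2n-1}$ group, then $H=N\rtimes\Z$ with $N$ a $\PD_{2n-2}$ group. For $n=2$, the $\PD_2$ groups above are fundamental groups of closed orientable surfaces.
\end{theorem}

For surfaces this gives the following answer to the question raised above.

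\begin{theorem}\label{thm:surfaces}
Let $X$ be a compact aspherical K\"ahler surface and let $H<\pi_1(X)$ be finitely presented.
\begin{enumerate}
\item[(i)] Either $H$ has a finite classifying space, or $\hd H\leq 2$. In particular, $H_k(H;\Z)$ is finitely generated for every $k$.
\item[(ii)] If $\Z H$ embeds in a left Noetherian ring, then $H$ is of type $\FP$.
\end{enumerate}
\end{theorem}

\begin{proof}
Subgroups of finite index have finite classifying spaces. So do finitely presented groups of type $\FL$ \cite[VIII.7]{Br}. Hence (i) follows from Theorem \ref{thm:groups}.

For (ii) we may assume $\hd H\leq 2$, and we use an argument going back to J{\o}ndrup \cite{Jo}. Take a free resolution $F_*\to\Z$ with $F_0$, $F_1$ and $F_2=(\Z H)^m$ of finite rank. The module $L=\ker(F_1\to F_0)$ is flat. Let $P=\ker(F_2\to L)$, and let $\Lambda\supset\Z H$ be left Noetherian. Finitely many elements $p_i\in P$ generate $\Lambda P\subset\Lambda^m$. Since $L$ is flat, there is a homomorphism $\rho\colon F_2\to P$ fixing all the $p_i$ \cite[Theorem 4.23]{Lam}. Its $\Lambda$--linear extension is the identity on $\Lambda P$, so $\rho$ is a retraction. Thus $L$ is finitely generated and projective.
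\end{proof}

Let us list some consequences.
\begin{itemize}
\item Every orientable $\PD_3$ subgroup of the fundamental group of a compact aspherical K\"ahler surface is a $3$--manifold group, namely that of a surface bundle over the circle.
\item A closed, orientable, irreducible and aspherical $3$--manifold whose fundamental group embeds in such a group fibres over the circle, by \cite{St62}. No finite cover is needed.
\item Theorem \ref{thm:surfaces}(ii) applies to every finitely presented subgroup when $\pi_1(X)$ is linear in characteristic zero. Indeed, $H$ then embeds in some $\mathrm{GL}_m(\Z_p)$ \cite{Ca}, whose completed group ring is Noetherian \cite{La}. It also applies when $\pi_1(X)$ is locally indicable, since $\Z H$ then embeds in a division ring \cite{JL}. This covers the quotients of the ball and of the bidisc, and all Kodaira fibrations.
\end{itemize}

Two points are left open. We do not know whether the ring--theoretic hypothesis in Theorem \ref{thm:surfaces}(ii), which is used only when $\hd H\leq 2$, can be dropped. Nor do we know whether $N$ can always be taken to be a Poincar\'e duality group in Theorem \ref{thm:groups}(ii).

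\section{Ingredients of the proof}

The ends of $Y$ will be exhausted by pluriharmonic functions. If these were Morse, all their critical points would have index $n$, and the condition $\FP_n$ would leave room for only finitely many. In general the critical sets have positive dimension and contribute homology in many degrees. One must then show that the contributions of different levels do not cancel, and that those above the middle degree are controlled by those below it.

We first construct the functions, and then prove the two facts about their level sets that deal with these difficulties. The manifold $Y$ carries the K\"ahler metric lifted from $X$, which is complete and of bounded geometry. Homology is integral unless stated otherwise.

\subsection{Pluriharmonic functions on the ends}

An end of $Y$, with smooth compact boundary, is \emph{hyperbolic} if it carries a non--zero bounded harmonic function vanishing on its boundary, and \emph{parabolic} otherwise. There is a positive Green function on $Y$ exactly when some end is hyperbolic. A hyperbolic end is \emph{regular} if the minimal Green function tends to zero at infinity along it. We use two known results:
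\begin{enumerate}
\item[(a)] A parabolic end carries, outside a compact set, a harmonic function tending to $+\infty$ at infinity. This is Nakai's theorem; see \cite{HN}, applied to the double of the end.
\item[(b)] A complete K\"ahler manifold of bounded geometry with at least two ends, one of which is hyperbolic and not regular, has a proper holomorphic map onto a Riemann surface \cite[Theorem 5.4]{NR16}.
\end{enumerate}

Suppose that $f\colon Y\to S$ is a proper holomorphic map onto a Riemann surface. By Stein factorization we may assume that its fibres are connected. Then $\pi_1(S)$ is a quotient of $H$. If $H$ is finitely generated, $S$ therefore has finitely many ends, and each of them is an annulus.

The method of the next lemma is that of \cite[\S 2]{NR95}, and the gradient bound in it goes back to Sullivan \cite{Su}. We include the proof to have the statement in the form we need.

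\begin{lemma}\label{lem:two}
Suppose that $H$ is finitely generated, that $Y$ has two ends, and that $\tilde e(Y)=2$. Then there is a proper pluriharmonic function from $Y$ onto an open interval.
\end{lemma}

\begin{proof}
Suppose first that there is a map $f\colon Y\to S$ as above. Then $S$ has two annular ends. Since $\tilde e(Y)=2$, each of them has connected preimage in $\wt X$, so its fundamental group surjects onto $\pi_1(S)$. Hence $S$ is an annulus $\{r<|z|<R\}$, and $\log|f|$ is the required function.

By (b), we may now assume that each of the ends $E_+$, $E_-$ is parabolic or regular. Choose a smooth function $v$ on $Y$ as follows. Near infinity in $E_\pm$, it equals $\pm1$ if that end is regular, and it equals $\pm h_\pm$, with $h_\pm$ as in (a), if that end is parabolic. Then $\Delta v$ has compact support. We look for a bounded solution of $\Delta w=\Delta v$ tending to zero along the regular ends.

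If some end is regular, the Green operator provides $w$. If both are parabolic, the fluxes of $h_\pm$ are positive, and we rescale $h_-$ so that $\int\Delta v=0$. Solve $\Delta w_j=\Delta v$ with Neumann conditions on an exhaustion by smooth connected domains. Normalize $w_j$ to have mean zero on a fixed such domain containing the support of $\Delta v$. The Poincar\'e inequality on that domain bounds the energies of the $w_j$. Elliptic estimates then bound $w_j$ near the support of $\Delta v$, and the maximum principle bounds it everywhere. A subsequence converges to $w$.

The harmonic function $u=v-w$ has limits $\ell_-<\ell_+$, possibly infinite, along the two ends. By the maximum principle it is a proper map onto $(\ell_-,\ell_+)$. Its flux $\Phi$ through a regular level does not depend on the level, so the coarea formula gives
\begin{equation}\label{eq:flux}
\int_{\{s<u<t\}}|du|^2=\Phi\,(t-s).
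\end{equation}

Let $m(r)$ be the oscillation of $u$ on the ball of radius $r$ about a point. By \eqref{eq:flux} and the interior gradient estimate, for $r<r'\leq r_0$ we have
\[ m(r)\leq C(r'-r)^{-n}\,m(r')^{1/2}\leq \tfrac12 m(r')+C'(r'-r)^{-2n}, \]
with $r_0$, $C$, $C'$ independent of the point. The usual iteration bounds $m(r_0/2)$ uniformly. Hence $|du|$ is bounded.

There are compactly supported Lipschitz cut--off functions $\chi_j\to 1$ with $\int|d\chi_j|^2|du|^2\to0$. On an end where $u$ is bounded, its energy is finite by \eqref{eq:flux}, and we cut off using the distance. On an end where it is unbounded we use a fixed cut--off function of $u/j$, and the integral is $O(1/j)$.

Finally, let $\omega$ be the K\"ahler form. The real $(1,1)$--form $\sigma=dd^cu$ is primitive, so $\sigma^2\wedge\omega^{n-2}=-c_n|\sigma|^2\omega^n$ with $c_n>0$. Stokes' theorem and the Cauchy--Schwarz inequality give
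\[ \int\chi_j^2|\sigma|^2\leq C\int|d\chi_j|^2|du|^2\longrightarrow 0 . \]
Thus $u$ is pluriharmonic.
\end{proof}

\begin{definition}
A \emph{pluriharmonic collar} is a closed non--compact domain $E\subset Y$, together with a pluriharmonic function $u$ defined near $E$, such that $u\colon E\to[a,b)$ is proper, $a$ is a regular value, and $\partial E=E\cap u^{-1}(a)$. We allow $b=\infty$.
\end{definition}

\begin{proposition}\label{prop:collars}
If $H$ is finitely generated and $\tilde e(Y)\geq2$, then $Y$ is obtained from a compact domain by attaching finitely many disjoint pluriharmonic collars along its boundary.
\end{proposition}

\begin{proof}
If $\tilde e(Y)\geq3$, take $f\colon Y\to S$ as in Proposition \ref{prop:NR}. Identify each end of $S$ with an annulus $\{r<|z|<R\}$, so that infinity corresponds to $|z|\to R$. The part of $Y$ lying beyond a regular level of $\log|z\circ f|$ is a collar.

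If $\tilde e(Y)=2$, then for all large $K$ the set $\wt X\setminus\wt K$ has two deep components. The subgroup $H'$ preserving each of them has index at most $2$, and $Y'=\wt X/H'$ has two ends. Lemma \ref{lem:two} gives collars on $Y'$, defined by $u$ and $-u$. If $H'\neq H$, then $Y$ has one end, and each end of $Y'$ is mapped isomorphically onto it.
\end{proof}

\subsection{Gradient flows of pluriharmonic functions}

Fix a collar $(E,u)$. For regular values $s<t$ we write
\[ M_s=u^{-1}(s),\qquad E_{s,t}=u^{-1}([s,t]). \]
The form $\alpha=2\partial u$ is holomorphic and closed, and $\operatorname{Re}\alpha=du$. The critical set of $u$ in $E_{s,t}$ is the zero set of $\alpha$. It is compact and analytic, so it has finitely many connected components. Local primitives of $\alpha$ are locally constant along such a component $Z$. Normalized to vanish on $Z$, they patch to a holomorphic function $f_Z$ on a connected neighborhood of $Z$, with
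\[ df_Z=\alpha,\qquad f_Z|_Z=0 . \]
In particular, $u$ has finitely many critical values in $[s,t]$.

The idea of the next lemma is to move along straight lines of generic slope in the plane of periods of $\alpha$. It is in the spirit of Simpson's Lefschetz theorem for holomorphic $1$--forms \cite{Si}, and is familiar from the theory of Stokes rays; see \cite{KS}.

\begin{lemma}\label{lem:slope}
There is a vector field $\xi$ on $E_{s,t}$ that vanishes on the critical set, satisfies $du(\xi)>0$ elsewhere, and has no non--constant trajectory remaining in $E_{s,t}$ for all positive and negative times.
\end{lemma}

\begin{proof}
Let $\Pi\subset\C$ be the set of integrals of $\alpha$ along paths in $E_{s,t}$ with both endpoints in the critical set. Using the functions $f_Z$, the endpoints can be moved to fixed base points, one on each component, without changing the integral. So $\Pi$ is countable. Choose $\theta\in(-\pi/2,\pi/2)$ such that the ray $e^{i\theta}\R_{>0}$ misses $\Pi$, and put
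\[ \xi=\cos\theta\,\nabla u+\sin\theta\,J\nabla u,\qquad\text{so that}\qquad \alpha(\xi)=e^{i\theta}|\nabla u|^2 . \]

Suppose that $\gamma\colon\R\to E_{s,t}$ is a non--constant trajectory. Since $u$ increases strictly along non--constant trajectories, the two limit sets of $\gamma$ consist of critical points. They are connected, so they lie in components $Z_-$ and $Z_+$. For large $\tau$ the number
\[ f_{Z_-}(\gamma(-\tau))+\int_{\gamma|_{[-\tau,\tau]}}\alpha-f_{Z_+}(\gamma(\tau)) \]
belongs to $\Pi$ and does not depend on $\tau$. As $\tau\to\infty$ its first and last terms tend to zero. Hence it equals $e^{i\theta}\int_\R|\nabla u(\gamma(\tau))|^2d\tau$, which contradicts the choice of $\theta$.
\end{proof}

\begin{proposition}\label{prop:split}
For regular values $r<s<t$ and every $k$, the sequence
\[ 0\to H_k(\wt E_{r,s},\wt M_r)\to H_k(\wt E_{r,t},\wt M_r)\to H_k(\wt E_{s,t},\wt M_s)\to0 \]
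is exact.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:slope} to $E_{r,t}$. Let $A\subset M_s$ be the set of points whose backward trajectory never reaches $M_r$. Let $B\subset M_s$ be the set of points whose forward trajectory never reaches $M_t$. Both are compact, and by the lemma they are disjoint.

The flow identifies $(M_s\setminus B)\times[s,t]$ with an open subset of $E_{s,t}$, which contains the compact set $P=A\times[s,t]$. By excision, the composition
\[ H_*(\wt M_s,\wt M_s\setminus\wt A)\to H_*(\wt E_{s,t},\wt M_s\setminus\wt A)\to H_*(\wt E_{s,t},\wt E_{s,t}\setminus\wt P) \]
is an isomorphism. So the first arrow is injective, and the exact sequence of the triple shows that
\[ H_*(\wt E_{s,t},\wt M_s\setminus\wt A)\to H_*(\wt E_{s,t},\wt M_s) \]
is onto. Thus every class in $H_k(\wt E_{s,t},\wt M_s)\cong H_k(\wt E_{r,t},\wt E_{r,s})$ has a representative whose boundary lies in $\wt M_s\setminus\wt A$. The backward flow carries this boundary into $\wt M_r$, within $\wt E_{r,s}$. Hence all connecting maps of the triple $(\wt E_{r,t},\wt E_{r,s},\wt M_r)$ vanish.
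\end{proof}

\begin{lemma}\label{lem:sym}
If $[s,t]$ contains at most one critical value, then
\[ H_k(\wt E_{s,t},\wt M_s)\cong H_k(\wt E_{s,t},\wt M_t)\quad\text{for all }k. \]
\end{lemma}

\begin{proof}
We may assume that there is one critical value $c$. Around each critical component $Z$ choose a compact smooth neighborhood $B_Z$ on which $f_Z$ is defined, so that $u=c+\operatorname{Re}f_Z$ there. Take these neighborhoods disjoint and inside the interior of $E_{s,t}$. The set $f_Z^{-1}(0)$ is smooth away from $Z$, so by Sard's theorem we may take $\partial B_Z$ transverse to it. Then $f_Z|_{\partial B_Z}$ is a submersion over a small square $Q=[-\varepsilon,\varepsilon]^2\subset\C$. Put $T_Z=B_Z\cap f_Z^{-1}(Q)$. By Ehresmann's theorem, $f_Z\colon T_Z\to Q$ is a fibre bundle over $Q\setminus\{0\}$.

We may replace $[s,t]$ by $[c-\varepsilon,c+\varepsilon]$. The frontier of $T_Z$ in $E_{s,t}$ consists of the faces $T_Z\cap\partial B_Z$ and $T_Z\cap\{\operatorname{Im}f_Z=\pm\varepsilon\}$. The function $u$ is a submersion on each face and on their intersections. So, away from the critical set, there is a vector field $\zeta$ tangent to the faces with $du(\zeta)=1$. Its flow identifies the closure of $E_{s,t}\setminus\bigcup T_Z$, together with the faces, with a product over $[s,t]$. By excision,
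\[ H_*(\wt E_{s,t},\wt M_s)\cong\bigoplus_Z H_*(\wt T_Z,\wt T_Z^-),\qquad H_*(\wt E_{s,t},\wt M_t)\cong\bigoplus_Z H_*(\wt T_Z,\wt T_Z^+), \]
where $T_Z^-$ and $T_Z^+$ are the parts of $T_Z$ over the left and right sides of $Q$. Both are deformation retracts of the part of $T_Z$ over the union of the left, top and right sides. The two sums are therefore isomorphic.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:groups}}

We begin by showing that the finiteness hypothesis makes the collars homologically trivial near infinity.

\begin{lemma}\label{lem:acyclic}
Let $Y$ be of type $\FP_n$, and let $(E,u)$ be one of the collars in a decomposition as in Proposition \ref{prop:collars}. Then there is a regular value $t_0$ such that, for all regular values $t_0\leq s\leq t$, the inclusion of $\wt M_t$ in the preimage of $E_{\geq s}=u^{-1}([s,b))$ induces an isomorphism in homology.
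\end{lemma}

\begin{proof}
Let $K$ be the compact domain of the decomposition. The relative singular complex $C_*(\wt X,\wt K)$ is homotopy equivalent to the cone of $C_*(\wt K)\to C_*(\wt X)$. Hence there is a homotopy equivalence $\phi\colon P_*\to C_*(\wt X,\wt K)$ over $\Z H$ with $P_k$ finitely generated for $k\leq n$. In these degrees the image of $\phi$ is supported in $\wt K'$, for a single compact set $K'\supset K$. It follows that $H_k(\wt K',\wt K)\to H_k(\wt X,\wt K)$ is onto for $k\leq n$. By excision, there is a regular value $t_0$ such that
\[ H_k(\wt E_{a,t_0},\wt M_a)\to H_k(\wt E,\wt M_a) \]
is onto for $k\leq n$.

By Proposition \ref{prop:split}, the groups $H_k(\wt E_{a,t},\wt M_a)$ form an increasing family of subgroups of $H_k(\wt E,\wt M_a)$, with successive quotients $H_k(\wt E_{s,t},\wt M_s)$. We conclude that
\[ H_k(\wt E_{s,t},\wt M_s)=0\qquad\text{for }k\leq n\text{ and }t_0\leq s<t. \]

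Assume in addition that $[s,t]$ contains at most one critical value. By Lemma \ref{lem:sym}, the free $\Z H$--complex $C_*(\wt E_{s,t},\wt M_t)$ has no homology in degrees $\leq n$ either. It therefore has no cohomology in those degrees, with any coefficients. Poincar\'e--Lefschetz duality gives
\[ H_{2n-k}(\wt E_{s,t},\wt M_s)\cong H^k(E_{s,t},M_t;\Z H)=0\qquad\text{for }k\leq n. \]
So the pair $(\wt E_{s,t},\wt M_s)$ is acyclic, and by Lemma \ref{lem:sym} so is $(\wt E_{s,t},\wt M_t)$. Subdividing, the same holds for any regular values $t_0\leq s<t$. The lemma follows by passing to the direct limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decompose $Y$ as in Proposition \ref{prop:collars}. Let $U$ be obtained by truncating each collar at a regular level beyond the value $t_0$ of Lemma \ref{lem:acyclic}. Then $H_*(\wt X,\wt U)=0$ by excision. On a regular level of $u$, the closed form $\operatorname{Im}\alpha$ has no zeros and its kernel is the complex tangent distribution. Hence $\partial U$ is Levi--flat, and its components fibre over the circle by Tischler's theorem \cite{Ti}.
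\end{proof}

From now on $X$ is aspherical and $H$ has infinite index. We shall use the fact that a group acting freely, properly and cocompactly on an acyclic $d$--manifold without boundary is a $\PD_d$ group. For $d=2$ that manifold is a plane, so the group is the fundamental group of the quotient surface.

\begin{lemma}\label{lem:one}
If $\tilde e(Y)=1$, then $\hd H\leq 2n-2$.
\end{lemma}

\begin{proof}
Exhaust $Y$ by compact domains $K$ whose complements have no relatively compact components. Each $\wt X\setminus\wt K$ is connected, so $H_j(\wt X,\wt X\setminus\wt K)=0$ for $j\leq1$. For every $\Z H$--module $V$ and $j\leq 1$ we obtain
\[ H_{2n-j}(H;V)\cong H^j_c(Y;V)=\varinjlim H^j(Y,Y\setminus K;V)=0. \qedhere \]
\end{proof}

The part of the next lemma that concerns the normalizer is known; compare \cite{DG}.

\begin{lemma}\label{lem:three}
If $H$ is of type $\FP_n$ and $\tilde e(Y)\geq3$, then alternative \emph{(i)} of Theorem \ref{thm:groups} holds.
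\end{lemma}

\begin{proof}
Take $f\colon Y\to S$ as in Proposition \ref{prop:NR}, and let $N$ be the image in $H$ of the fundamental group of a smooth fibre. Then $N$ is normal, and $H/N$ is the fundamental group of the orbifold obtained by marking each point of $S$ with the greatest common divisor of the multiplicities in its fibre (see \cite{CKO}). As $S$ is open, $H/N$ is a finitely generated free product of cyclic groups, hence virtually free. Passing to a finite index subgroup of $H$, and to the corresponding covering of the orbifold, we may assume that $F=H/N=\pi_1(S)$ is free. Thus $H=N\rtimes F$.

The group $F$ is non--trivial. Otherwise $S$ would be exhausted by discs. The preimage in $Y$ of the complement of a disc is connected and contains a smooth fibre, so its fundamental group would surject onto $H=N$. This would give $\tilde e(Y)=1$.

Let $\wt S$ be the universal cover of $S$. The map $f$ lifts to a proper map $\wt X/N\to\wt S$ with the same fibres. For a regular value $p\in\wt S$, the preimage $W_p\subset\wt X$ is a connected manifold on which $N$ acts cocompactly.

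The smooth fibres $W_p/N$ are homologous, so they have equal volumes. By Lelong's lower bound for the volume of an analytic set in a ball, their diameters in $\wt X/N$ are bounded by some $D$. Since $W_p$ is connected, for any $x\in W_p$ the group $N$ is generated by elements moving $x$ at most $2D+1$. The smooth fibres are dense and $G$ acts cocompactly. Hence every conjugate of $N$ in $G$ is generated by a subset of one fixed finite set. So $N$ has finitely many conjugates, and its normalizer $\Gamma$ has finite index in $G$.

The group $\Gamma$ acts holomorphically on $\wt X/N$. It permutes the fibres, because they are the maximal connected compact analytic subsets. It therefore acts on $\wt S$ and permutes the manifolds $W_p$.

It remains to show that $W_p$ is acyclic. Let $z$ be a cycle of positive degree in $W_p$. It bounds a chain in $\wt X$. Fix a collar $E$ defined by $f$, as in the proof of Proposition \ref{prop:collars}, and let $t_0$ be as in Lemma \ref{lem:acyclic}. The set $\wt E_{\geq t_0}$ contains arbitrarily large balls, and $\Gamma$ acts cocompactly on $\wt X$. After a translation by $\Gamma$, the chain therefore lies in the interior of $\wt E_{\geq t_0}$. Transporting $z$ to a nearby fibre, we may assume that $W_p\subset\wt M_t$ for a regular value $t>t_0$. By Lemma \ref{lem:acyclic}, $z$ bounds in $\wt M_t$.

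Now $M_t$ is a smooth bundle over a circle surrounding an end of $S$. This circle has infinite order in $F$, because $S$ is not simply connected. So the component of $\wt M_t$ containing $W_p$ is $W_p\times\R$, and $z$ bounds in $W_p$. Hence $N$ is a $\PD_{2n-2}$ group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
The subgroup $H$ has infinite index, and $\tilde e(Y)\geq2$ by Lemma \ref{lem:one}. Let $U$ be given by Theorem \ref{thm:main}. Then $\wt U$ is acyclic, so its simplicial chains form a finite free resolution of $\Z$ over $\Z H$. Thus $H$ is of type $\FL$. If $\tilde e(Y)\geq3$, Lemma \ref{lem:three} gives (i).

Suppose that $\tilde e(Y)=2$, and replace $H$ by the subgroup of index at most $2$ preserving both filtered ends. Take $u$ as in Lemma \ref{lem:two}, build $U$ from the collars that it defines, and let $M=u^{-1}(t)$ be the upper boundary of $U$. By the maximum principle all components of $\wt X\setminus\wt M$ are deep. So there is exactly one on each side of $\wt M$. Lemma \ref{lem:acyclic} then shows that $\wt M$ is connected. In other words, $M$ is connected and $\pi_1(M)\to H$ is onto.

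The closed form $\operatorname{Im}\alpha$ is defined on all of $Y$, and its restriction to $M$ has no zeros. Since $H^1(Y;\R)$ is finite dimensional, we can perturb it to a closed form on $Y$ with rational periods and the same property. After rescaling we obtain an epimorphism $\eta\colon H\to\Z$, and a fibration $M\to S^1$ inducing $\pi_1(M)\to H\to\Z$. Its fibre $\Sigma$ is connected, and $N=\ker\eta$ is the image of $\pi_1(\Sigma)$. So $N$ is finitely generated, which proves (ii). Moreover,
\begin{equation}\label{eq:product}
\wt M\cong\widehat\Sigma\times\R,
\end{equation}
where $\widehat\Sigma$ is the regular covering of $\Sigma$ with group $N$.

Finally, let $H$ be an orientable $\PD_{2n-1}$ group. For any domain $U$ as in the proof of Theorem \ref{thm:main}, duality and the acyclicity of $\wt U$ give $H$--equivariant isomorphisms
\[ H^k(H;\Z H)\cong H_{2n-k}(\wt U,\partial\wt U)\cong\overline H_{2n-k-1}(\partial\wt U), \]
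where $\overline H$ denotes reduced homology. The left side is the trivial module $\Z$ for $k=2n-1$, and vanishes otherwise. So $\partial\wt U$ has two components, both acyclic and both preserved by $H$. Since $U$ can be taken arbitrarily large, Lemma \ref{lem:acyclic} shows that $\tilde e(Y)=2$ and that $H$ preserves both filtered ends. The previous argument thus applies to $H$ itself. By \eqref{eq:product}, $\widehat\Sigma$ is acyclic, and $H=N\rtimes\Z$ with $N$ a $\PD_{2n-2}$ group. For $n=2$ we get $\widehat\Sigma\cong\R^2$, so that $N=\pi_1(\Sigma)$ and $H=\pi_1(M)$.
\end{proof}

\end{document}
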